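\documentclass[a4paper]{article}
\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\title{Sliding paraboloids and metric SYZ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{Def}[thm]{Definition}
\newtheorem*{Notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CPSH}{\mathrm{CPSH}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Vol}{\mathrm{Vol}}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Yang Li's theorem that the non-archimedean Calabi-Yau potential of a polarised maximal degeneration has the weak comparison property. The proof does not use his valuative independence hypothesis, so the metric SYZ conjecture follows without any canonical basis.
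\end{abstract}

\section{Introduction}

Consider a meromorphic family $X\to\mathbb{D}^*$ of $n$-dimensional compact Calabi-Yau (CY) manifolds, polarised by a relatively ample line bundle $L$. Each fibre $X_t$ carries a Ricci-flat K\"ahler metric in the class $c_1(L)$. The family is a \emph{maximal degeneration} when its essential skeleton $Sk(X)$ has dimension $n$. In this case the proposal of Strominger-Yau-Zaslow \cite{SYZ} has the following metric form.

\begin{conj}\label{conj:SYZ}
(Metric SYZ conjecture) For a polarised maximal degeneration and small $t$, the fibre $X_t$ contains an open set fibred by special Lagrangian tori, whose share of the total volume tends to $1$ as $t\to0$.
\end{conj}

After work on special families, such as \cite{GrossWilson,LiFermat,HJMM,LiFano}, the conjecture was recently settled by Y. Li \cite{LiNA,LiVal} and Blum-Liu \cite{BlumLiu} through \emph{non-archimedean (NA) geometry}. Their route has three stages.

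\begin{enumerate}
\item Base change to $K=\C(\!(t)\!)$ gives a variety $X_K$, with Berkovich space $X_K^{an}$. An SNC model $\mathcal{X}$ has a dual complex $\Delta_{\mathcal{X}}\subset X_K^{an}$ and a retraction $r_{\mathcal{X}}:X_K^{an}\to\Delta_{\mathcal{X}}$, and $Sk(X)$ is a subcomplex of $\Delta_{\mathcal{X}}$. The normalised CY volume forms converge to a probability measure $\mu_0$, which is a Lebesgue measure on the $n$-dimensional faces of $Sk(X)$ \cite{BJ}. The \emph{NA CY potential} $\phi_0$ is the continuous semipositive solution of the NA Monge-Amp\`ere equation $\MA(\phi_0)=(L^n)\mu_0$, provided by \cite{BFJ,BGJKM}. Potentials are taken relative to a model of $L$ on $\mathcal{X}$.

\item Li reduced the conjecture to a property of $\phi_0$.

\begin{Def}
The \emph{weak comparison property} holds for $\mathcal{X}$ if $\phi_0=\phi_0\circ r_{\mathcal{X}}$ on $r_{\mathcal{X}}^{-1}(U)$, for some open $U\subset Sk(X)$ with $\mu_0(U)=1$.
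\end{Def}

\begin{thm}\label{thm:reduction}
(\cite{LiNA}, as formulated in \cite[Thm. 1.4]{LiVal}) Conjecture \ref{conj:SYZ} is true for every polarised maximal degeneration having a semistable SNC model with the weak comparison property.
\end{thm}

\item A $K$-basis $\{\theta_\alpha\}$ of $H^0(X_K,lL)$ is \emph{valuatively independent} if $|\sum a_\alpha\theta_\alpha|=\max|a_\alpha\theta_\alpha|$ on $Sk(X)$ for all $a_\alpha\in K$. The main theorem of \cite{LiVal} (Thm. 1.8 there) derives the weak comparison property from the existence of such bases for all $l$. It is extended in \cite[Thm. 4.2]{LiVal} to all measures absolutely continuous with respect to $\mu_0$. The proof builds a cost function from the bases and analyses it through Okounkov bodies. Blum-Liu \cite{BlumLiu} construct the bases, for a multiple of $L$, using the minimal model programme.
\end{enumerate}

We replace the third stage by a direct argument, which uses neither the bases nor the CY condition.

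\begin{thm}\label{thm:main}
Let $X_K$ be a smooth connected projective variety of dimension $n\geq1$ over $K$, with an ample line bundle $L$ and an SNC model $\mathcal{X}$. Let $\mu$ be a probability measure on $\Delta_{\mathcal{X}}$, absolutely continuous with respect to the Lebesgue measure on the $n$-dimensional faces, and let $\varphi$ be a continuous semipositive potential with
\[
\MA(\varphi)=(L^n)\mu.
\]
Then the union of the open $n$-dimensional faces contains an open set $U$ with $\mu(U)=1$, such that $\varphi=\varphi\circ r_{\mathcal{X}}$ on $r_{\mathcal{X}}^{-1}(U)$.
\end{thm}

When $\mu$ is supported on $Sk(X)$, we may intersect $U$ with $Sk(X)$. For $\mu=\mu_0$ the resulting set is also dense, since $Sk(X)$ has pure dimension $n$ \cite{NicaiseXu}. This recovers \cite[Thm. 1.8, Thm. 4.2]{LiVal} without the hypothesis on bases. Semistable reduction and Thm. \ref{thm:reduction} then give the second assertion below.

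\begin{cor}
Every SNC model of a polarised maximal degeneration of compact CY manifolds has the weak comparison property. Hence Conjecture \ref{conj:SYZ} holds.
\end{cor}

The idea is to touch $\varphi$ from below by a Fubini-Study potential plus a linear function on $\Delta_{\mathcal{X}}$. If there is only one contact point, and $\varphi$ is differentiable there, then $\varphi$ factors through the retraction over a whole neighbourhood of that point. We then vary the linear function, which amounts to sliding a paraboloid. A volume count on the slopes shows that the contact points cannot all avoid a set of positive $\mu$-measure.

\begin{rmk}
Several ideas are borrowed. Li \cite[Sections 3.5, 3.6]{LiVal} already obtains factorisation from a dominant monomial together with the domination principle, and he uses orthogonality to discard a null set in \cite[Section 4.1]{LiVal}. Lemma \ref{lem:contact} is a variant of an estimate in \cite[Section 7]{BFJ}, and envelopes of the same shape appear in complex pluripotential theory \cite{DDL,GuedjLu}. Measuring the contact set of sliding paraboloids is the Alexandrov-Bakelman-Pucci method, in the form used by Cabr\'e \cite{Cabre} and Savin \cite{Savin}. The new step is to apply this method to a Fubini-Study approximation, where it does the work of the canonical basis.
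\end{rmk}

\begin{rmk}
The bases also yield an optimal transport description of $\phi_0$ in \cite{LiVal}, which we do not recover. A different approach to the comparison property is studied by Amini-Piquerez-Wu \cite{APW}; it applies when a tropical Monge-Amp\`ere equation is solvable.
\end{rmk}

\textbf{Organisation}. Section \ref{sec:background} states the standard facts that we quote. Section \ref{sec:contact} proves the factorisation criterion and a lower bound for the mass of contact sets. Section \ref{sec:proof} proves Thm. \ref{thm:main}. No result of \cite{LiVal} or \cite{BlumLiu} is used in these sections.

\section{Background on non-archimedean pluripotential theory}\label{sec:background}

From now on $X_K$, $L$ and $\mathcal{X}$ are as in Thm. \ref{thm:main}. Our references are \cite{BFJsemi,BFJ}.

\subsection{Dual complex and retraction map}

The model $\mathcal{X}$ is regular, flat and projective over $\C[\![t]\!]$, and its central fibre $\sum_{i\in I}m_iE_i$ has simple normal crossing support. As in \cite{BFJsemi}, we assume that all intersections of the $E_i$ are connected or empty. This is achieved by blowing up strata, which subdivides the dual complex but changes neither its image in $X_K^{an}$ nor the retraction \cite[Section 3.1]{MN}. So there is no loss of generality in Thm. \ref{thm:main}.

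The dual complex is then the compact set
\[
\Delta=\Delta_{\mathcal{X}}=\Big\{x\in\R_{\geq0}^I:\ \sum_i m_ix_i=1,\ \bigcap_{x_i>0}E_i\neq\emptyset\Big\}.
\]
We give $\R^I$ its Euclidean inner product, so that $|x|\leq1$ on $\Delta$. Viewing a point $v\in X_K^{an}$ as a semivaluation, the retraction is the continuous map
\[
r=r_{\mathcal{X}}=(r_i)_{i\in I}:X_K^{an}\to\Delta,\qquad r_i(v)=v(z_i),
\]
where $z_i$ is a local equation of $E_i$ at the centre of $v$. Sending $x\in\Delta$ to the monomial valuation with weights $x$ is a continuous section of $r$, by which we regard $\Delta$ as a subset of $X_K^{an}$.

\subsection{Fubini-Study and semipositive potentials}

Fix a $\Q$-line bundle $\mathcal{L}$ on $\mathcal{X}$ extending $L$. We write $|s|$ for the norm of a section in the model metric of $\mathcal{L}$, and identify the metric $|\cdot|e^{-\phi}$ with its potential $\phi$. A \emph{Fubini-Study potential} is a function
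\begin{equation}\label{eqn:FS}
w=\frac1l\max_k\,(\log|s_k|-c_k),\qquad c_k\in\R,
\end{equation}
where $l\mathcal{L}$ is a line bundle and the finitely many nonzero $s_k\in H^0(X_K,lL)$ have no common zero. Multiplying sections shows that rational convex combinations of Fubini-Study potentials are Fubini-Study. By global generation, an ample $\Q$-line bundle extending $L$ on any model has a Fubini-Study potential.

The set $\CPSH$ of \emph{continuous semipositive potentials} is the closure of the Fubini-Study potentials in $C^0(X_K^{an})$. It is convex, and stable under finite maxima and addition of constants.

\subsection{NA Monge-Amp\`ere measure}\label{sec:MA}

Each $\phi\in\CPSH$ has a positive Radon measure $\MA(\phi)$ of mass $(L^n)$. We use four of its properties, in which $\phi,\psi\in\CPSH$.

\begin{enumerate}
\item (Positivity \cite[Section 3]{BFJ}) Mixed Monge-Amp\`ere measures are multilinear and positive, so $\MA((1-\tau)\psi+\tau\phi)\geq(1-\tau)^n\MA(\psi)$ for $0\leq\tau\leq1$.

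\item (Comparison principle \cite[Cor. 5.3]{BFJ}) We have
\[
\int_{\{\psi<\phi\}}\MA(\phi)\leq\int_{\{\psi<\phi\}}\MA(\psi).
\]

\item (Domination principle \cite[Lemma 8.4]{BFJ}) If $\MA(\phi)$ is supported on $\Delta$ and $\psi\leq\phi$ on $\Delta$, then $\psi\leq\phi$ on $X_K^{an}$.

\item (Orthogonality) For $f\in C^0(X_K^{an})$ there is a largest $P(f)\in\CPSH$ below $f$ \cite[Thm. 8.3]{BFJsemi}, and $\MA(P(f))$ is concentrated on $\{P(f)=f\}$. See \cite[Appendix A]{BFJ}, and \cite[Thm. C]{BGJKM} for general $X_K$.
\end{enumerate}

\subsection{Convex functions on a face}\label{sec:convex}

\begin{Notation}
The letter $\sigma$ denotes an open $n$-dimensional face of $\Delta$. It is an open subset of $\Delta$, since $\dim\Delta\leq n$. Let $T\subset\R^I$ be the $n$-dimensional linear subspace parallel to $\sigma$, and let $x\mapsto\bar x$ be the orthogonal projection to $T$. On $\sigma$ this projection is a translation. We write $\Vol$ for the Lebesgue measure on $\sigma$ or on $T$.
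\end{Notation}

For a convex function $u:\sigma\to\R$, let $\partial u(x)$ be the nonempty set of $p\in T$ such that $u-\langle p,\cdot\rangle$ is minimal at $x$, and put $\partial u(A)=\bigcup_{x\in A}\partial u(x)$. We recall two facts \cite[Sections 23--25]{Rockafellar}.

\begin{enumerate}
\item[(a)] The function $u$ is differentiable exactly where $\partial u(x)$ is a singleton, and these points form a Borel set of full measure. In particular, a convex function touching $u$ from below at such a point is differentiable there.

\item[(b)] If $x_j\to x\in\sigma$ and $p_j\in\partial u(x_j)$, then the sequence $p_j$ is bounded, and its limit points lie in $\partial u(x)$.
\end{enumerate}

\section{Contact points and potential theory}\label{sec:contact}

Let $\varphi$ and $\mu$ be as in Thm. \ref{thm:main}. We define $U$ to be the union of all open subsets $V$ of the open $n$-dimensional faces such that $\varphi=\varphi\circ r$ on $r^{-1}(V)$. Our task is to prove $\mu(U)=1$.

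\subsection{Dominant monomials}

\begin{lem}\label{lem:monomial}
Let $w$ be a Fubini-Study potential. Then $w|_\sigma$ is the maximum of finitely many affine functions. For $x\in\sigma$ we have $w\leq w(x)$ on $r^{-1}(x)$, with equality on the whole fibre if $w|_\sigma$ is differentiable at $x$.
\end{lem}

\begin{proof}
The face $\sigma$ corresponds to a closed point $\xi\in\mathcal{X}$ where $n+1$ components meet, with local equations $z_0,\ldots,z_n$. Every $v\in r^{-1}(\sigma)$ is centred at $\xi$. Let $s$ be one of the sections in (\ref{eqn:FS}). After multiplying by a power of $t$ and trivialising $l\mathcal{L}$, we may view $s$ as an element of $\mathcal{O}_{\mathcal{X},\xi}$, with expansion $\sum\lambda_\beta z^\beta\in\C[\![z_0,\ldots,z_n]\!]$. By the definition of monomial valuations,
\begin{equation}\label{eqn:monomial}
\log|s|(x)=\max_{\lambda_\beta\neq0}\,-\langle\beta,x\rangle,\qquad x\in\sigma.
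\end{equation}
Only exponents that are minimal for the componentwise order can attain the maximum, and there are finitely many of these. This proves the first claim.

Let $r(v)=x$. The remainder of $s$ after the terms of degree less than $N$ lies in $\mathfrak{m}_\xi^N$, so its valuation under $v$ is at least $N\min_{0\leq i\leq n}x_i$. For large $N$, the ultrametric inequality gives $|s|(v)\leq|s|(x)$, with equality if a single exponent attains the maximum in (\ref{eqn:monomial}). In particular $w(v)\leq w(x)$.

Suppose $w|_\sigma$ is differentiable at $x$, and choose $s$ attaining the maximum in (\ref{eqn:FS}) at $x$. By (a), $\log|s|$ is differentiable at $x$ along $\sigma$. The exponents attaining the maximum in (\ref{eqn:monomial}) therefore define the same affine function on $\sigma$. They coincide, because $\sigma$ spans $\R^{n+1}$. Thus $|s|(v)=|s|(x)$, and $w(v)\geq w(x)$.
\end{proof}

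Passing to uniform limits, we see that $\varphi|_\sigma$ is convex and that $\varphi\leq\varphi\circ r$ on $r^{-1}(\sigma)$.

\subsection{Factorisation near a unique contact point}

\begin{prop}\label{prop:criterion}
Let $w$ be a Fubini-Study potential and let $b_0\in\R^I$, such that $w+\langle b,r\rangle\in\CPSH$ for all $b$ near $b_0$. Suppose that the minimum over $\Delta$ of
\[
g=\varphi-w-\langle b_0,r\rangle
\]
is attained at a single point $y$, that $y\in\sigma$, and that $\varphi|_\sigma$ is differentiable at $y$. Then $y\in U$.
\end{prop}

\begin{proof}
On $\sigma$, the convex function $w+\langle b_0,\cdot\rangle+g(y)$ touches $\varphi$ from below at $y$, so $w|_\sigma$ is differentiable at $y$ by (a). Being a finite maximum of affine functions, it is affine on an open ball $V\subset\sigma$ around $y$. By Lemma \ref{lem:monomial}, $w=w\circ r$ on $r^{-1}(V)$.

The function $g|_V$ is convex, with zero gradient at $y$. For each $x\in V$ choose a subgradient $p_x\in T$ of $g|_V$ at $x$, so that
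\begin{equation}\label{eqn:support}
g\geq g(x)+\langle p_x,r-x\rangle
\end{equation}
holds on $V$. As $x\to y$ we have $p_x\to0$ by (b), so the right hand side tends uniformly to $g(y)$. But $g(y)$ is strictly less than the minimum of $g$ on the compact set $\Delta\setminus V$. Hence for all $x$ near $y$, the inequality (\ref{eqn:support}) holds on all of $\Delta$.

This inequality has the form $\varphi\geq w+\langle b_0+p_x,r\rangle+\mathrm{const}$, and for $x$ near $y$ the right hand side lies in $\CPSH$. By the domination principle, (\ref{eqn:support}) holds on $X_K^{an}$. On the fibre $r^{-1}(x)$, where $w$ and $r$ are constant, it reads $\varphi\geq\varphi(x)$. Since also $\varphi\leq\varphi\circ r$, we have $\varphi=\varphi(x)$ on $r^{-1}(x)$ for all $x$ near $y$.
\end{proof}

\subsection{Envelopes and contact sets}

The next two lemmas let us touch $\varphi$ from below by a potential containing a paraboloid, on a set of nearly full measure.

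\begin{lem}\label{lem:paraboloid}
There are a Fubini-Study potential $\chi$ and $\epsilon>0$, such that $\chi+\langle b,r\rangle\in\CPSH$ whenever $|b|\leq2\epsilon$, and $\chi+\frac\epsilon2|r|^2\in\CPSH$.
\end{lem}

\begin{proof}
On some higher model $\rho:\mathcal{X}'\to\mathcal{X}$, the bundle $L$ extends to an ample $\Q$-line bundle $\mathcal{L}'$ \cite[Lemma 1.4, Cor. 1.5]{BFJsemi}. Let $\chi$ be its potential. For small rational $\eta>0$ the bundles $\mathcal{L}'\pm\eta\rho^*E_i$ are ample, so their potentials $\chi\pm\eta r_i$ lie in $\CPSH$. The convexity of $\CPSH$ gives the first claim. For the second, write
\[
\chi+\tfrac\epsilon2|r|^2=\max_{a\in\Delta}\big(\chi+\epsilon\langle a,r\rangle-\tfrac\epsilon2|a|^2\big).
\]
This is a uniform limit of maxima over finite subsets of $\Delta$.
\end{proof}

\begin{lem}\label{lem:contact}
For any $\phi\in\CPSH$ and $0<\tau<1$, there is $\psi\in\CPSH$ such that $(1-\tau)\psi+\tau\phi\leq\varphi$, with equality on a closed set of $\mu$-measure at least $(1-\tau)^n$.
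\end{lem}

\begin{proof}
Put $\psi=P\big(\frac{\varphi-\tau\phi}{1-\tau}\big)$ and $h=(1-\tau)\psi+\tau\phi\leq\varphi$. By orthogonality, $\MA(\psi)$ is concentrated on $\{h=\varphi\}$. By positivity, $\MA(h)$ gives this set mass at least $(1-\tau)^n(L^n)$. The comparison principle yields
\[
\int_{\{h<\varphi\}}\MA(\varphi)\leq\int_{\{h<\varphi\}}\MA(h)\leq\big(1-(1-\tau)^n\big)(L^n).\qedhere
\]
\end{proof}

\section{Sliding paraboloids and weak comparison property}\label{sec:proof}

\begin{proof}[Proof of Thm. \ref{thm:main}]
Suppose that $\mu(\sigma\setminus U)>0$ for some open $n$-dimensional face $\sigma$, and write $u=\varphi|_\sigma$. We reach a contradiction in five steps.

\begin{enumerate}
\item (A compact contact set outside $U$) Take $\chi,\epsilon$ from Lemma \ref{lem:paraboloid}. Choose a rational $\tau\in(0,1)$ with $(1-\tau)^n+\mu(\sigma\setminus U)>1$, and put $\kappa=\tau\epsilon$. Lemma \ref{lem:contact}, applied to $\chi+\frac\epsilon2|r|^2$, gives $\psi\in\CPSH$ such that
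\begin{equation}\label{eqn:touch}
\varphi-(1-\tau)\psi-\tau\chi\geq\tfrac\kappa2|r|^2,
\end{equation}
with equality on a subset of $\sigma\setminus U$ of positive $\mu$-measure. By absolute continuity, this subset has positive Lebesgue measure. By (a) and inner regularity, it contains a compact set $A$ with $\Vol(A)>0$, at every point of which $u$ is differentiable. From now on $A$ and $\kappa$ are fixed.

\item (Fubini-Study approximation) Let $\delta>0$ be small enough that the compact set
\[
A_\delta=\{x\in\Delta:\ \mathrm{dist}(x,A)\leq\delta\}
\]
lies in $\sigma$. Choose a Fubini-Study potential $\psi'$ with $\sup|\psi'-\psi|\leq\kappa\delta^2/4$. Then $w=(1-\tau)\psi'+\tau\chi$ is Fubini-Study, and $w+\langle b,r\rangle\in\CPSH$ for $|b|\leq2\kappa$. For $a\in\sigma$ define
\[
g_a=\varphi-w-\kappa\langle a,r\rangle.
\]
If $a\in A$, then (\ref{eqn:touch}) is an equality at $a$, so for all $x\in\Delta$,
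\[
\begin{split}
g_a(x)-g_a(a)&\geq\tfrac\kappa2|x|^2-\tfrac\kappa2|a|^2-\kappa\langle a,x-a\rangle-\tfrac\kappa2\delta^2\\
&=\tfrac\kappa2\big(|x-a|^2-\delta^2\big).
\end{split}
\]
Hence for $a\in A$, every minimiser of $g_a$ on $\Delta$ lies in $A_\delta\subset\sigma$.

\item (Almost every contact point misses $A$) The function $m(a)=\min_\Delta g_a$ is concave on $\sigma$, being an infimum of affine functions of $a$. It is therefore differentiable on a Borel subset $A'\subset A$ with $\Vol(A')=\Vol(A)$.

Let $a\in A'$, and let $y$ minimise $g_a$ on $\Delta$. The affine function $a'\mapsto g_{a'}(y)$ touches $m$ from above at $a$, so $\kappa\bar y=-\nabla m(a)$. Since $y\in\sigma$ by Step 2, this determines $y$. Thus the minimiser $y(a)$ is unique, and it depends continuously on $a\in A'$ by (b).

If $y(a)$ belonged to $A$, then $u$ would be differentiable there, and Prop. \ref{prop:criterion} with $b_0=\kappa a$ would give $y(a)\in U$. As $A\cap U=\emptyset$, we conclude that
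\begin{equation}\label{eqn:miss}
y(a)\in A_\delta\setminus A,\qquad\forall a\in A'.
\end{equation}

\item (Volume of the slopes) By Lemma \ref{lem:monomial}, $w|_\sigma$ is the maximum of a finite list of affine functions. For $y\in\sigma$, let $p(y)\in T$ be the slope of the first function in the list that attains the maximum at $y$. Then $p$ is a Borel map with finitely many values. Define
\[
q:A'\to T,\qquad q(a)=p(y(a))+\kappa\bar a.
\]
For $y=y(a)$ and any $x\in\sigma\setminus\{y\}$, the inequality $g_a(x)>g_a(y)$ gives
\[
u(x)-u(y)>w(x)-w(y)+\kappa\langle a,x-y\rangle\geq\langle q(a),x-y\rangle.
\]
So $y(a)$ is the one and only point of $\sigma$ at which $q(a)$ is a subgradient of $u$.

This has two consequences. First, $q(a)\in\partial u(A_\delta)\setminus\partial u(A)$ by (\ref{eqn:miss}). Second, $q$ is injective, because $q(a)$ determines $y(a)$, hence $p(y(a))$, hence $a$. Now $A'$ is partitioned into finitely many Borel sets on which $p(y(a))$ is constant. On each of them $q$ is a dilation by $\kappa$ composed with a translation, and their images are disjoint. Therefore
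\begin{equation}\label{eqn:ABP}
\kappa^n\Vol(A)=\Vol(q(A'))\leq\Vol\big(\partial u(A_\delta)\setminus\partial u(A)\big).
\end{equation}

\item (Conclusion) By (b), the sets $\partial u(A_\delta)$ are compact, and they decrease to $\partial u(A)$ as $\delta\downarrow0$. So the right hand side of (\ref{eqn:ABP}) tends to zero, while the left hand side is positive and independent of $\delta$. This is a contradiction.
\end{enumerate}

Thus $\mu(\sigma\setminus U)=0$ for each of the finitely many open $n$-dimensional faces. These faces carry all the mass of $\mu$, so $\mu(U)=1$.
\end{proof}

\end{document}
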